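\documentclass[a4paper,12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rin}{\mathrm{in}}
\newcommand{\rout}{\mathrm{out}}
\newcommand{\ras}{\mathrm{as}}
\newcommand{\rmod}{\mathrm{mod}}
\newcommand{\ret}{\mathrm{ret}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eik}{\mathrm{eik}}
\newcommand{\soft}{\mathrm{soft}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sj}{\mathsf{j}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Adiabatic limit of the modified scattering matrix\\ in all orders of perturbation theory}
\author{Claude}
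\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duch defined the scattering matrix and the interacting fields of quantum electrodynamics and of a scalar model with long-range forces as adiabatic limits of Bogoliubov operators dressed with Dollard modifiers. He established the limit up to the second order for the scattering matrix and in the first order for some of the fields, and conjectured that it exists in all orders. We prove this conjecture in both models, for arbitrary profiles, sectors and photon energies. The matrix elements converge at a power rate. The limits depend on the profile in the conjectured way and, in quantum electrodynamics, are BRST invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

In quantum electrodynamics (QED) the Bogoliubov operator $S(g)$ has no limit when the switching function $g$ tends to one. Since the work of Dollard~\cite{Do} and of Kulish and Faddeev~\cite{KF} it has been expected that the divergences disappear when $S(g)$ is compared with a dynamics in which every charge carries its long-range field. Duch~\cite{Du}, building also on~\cite{MS}, made this proposal precise in the Epstein--Glaser framework~\cite{EG}, both in QED and in a scalar model. He conjectured that the resulting modified scattering matrix and modified interacting fields have an adiabatic limit in every order~\cite[Conj.~5.12]{Du}. He proved this up to the second order for the scattering matrix and in the first order for several fields~\cite[Thms.~6.1, 7.1]{Du}.

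To our knowledge these low-order theorems are the best rigorous results on the conjecture. All orders are under control for the scattering matrix of massive models~\cite{EG2} and for the Wightman and Green functions of models with massless fields~\cite{BS,Du2}. The classical arguments for the factorization of infrared divergences~\cite{YFS,We} are not mathematical proofs. Kawai and Stapp~\cite{KS} analysed all soft-photon corrections to a triangle graph. Among recent papers, the all-order construction of~\cite{ABCH} is formal, the all-order step is left open in~\cite{FS}, and~\cite{PU} concerns non-relativistic Coulomb scattering.

We prove the conjecture. More precisely, we obtain in both models:
\begin{itemize}
\item renormalization conditions that can be imposed in every order together with the usual axioms,
\item the adiabatic limit of the modified scattering matrix and of the modified retarded and advanced fields in every order, with an error $O(\epsilon^\gamma)$,
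\item the transformation law under a change of the profile and, in QED, the BRST invariance of the limits.
\end{itemize}

The proof uses the axioms of the time-ordered products and no Feynman integrals. Soft photons are treated by induction based on causal factorization. This follows the pattern of~\cite{BS,Du2}, which we extend to the electron mass shell by subtracting the familiar eikonal model. Hard photons cannot be avoided, because the Dollard modifiers create them. They split collinearly, and the products may collide far from the origin, as in the mechanism of Landshoff~\cite{La}. We control these processes by operator bounds, using Lorentz rescaling and almost orthogonality as in harmonic analysis~\cite{St}. Such collisions may also create slow electron pairs, whose Coulomb interaction grows like a power of time in perturbation theory. We suppress the pairs by giving the electron mass a small imaginary part, which is a variant of complex scaling~\cite{AC}. Finally, causality keeps hard photons away from the incoming and outgoing electrons. This step is related to the use of the Huygens principle in~\cite{Bu} and of vector fields in~\cite{Kl}.

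The paper is organized as follows. Sec.~\ref{sec:models} contains the definitions and the main theorem, and Sec.~\ref{sec:classes} the conventions for estimates. In Sec.~\ref{sec:complex} we continue the time-ordered products to complex mass. In Sec.~\ref{sec:soft} we fix the renormalization. Sec.~\ref{sec:photons} treats photon scattering and Sec.~\ref{sec:cone} the interior of the light cone. We combine these results in Sec.~\ref{sec:bounds} and prove the theorem in Sec.~\ref{sec:proof}. Two appendices contain elementary lemmas.

\medskip
\noindent{\it Notation:}
\begin{itemize}\setlength\itemsep{0em}
\item The signature is $(+,-,-,-)$, $|x|$ is the Euclidean norm, $\langle x\rangle=1+|x|$, and $V^\pm$ are the open light cones. We write $P\le Q$ if $Q-P\in\overline{V}^+$.
\item All massive particles are called electrons, and their mass is $1$. The invariant measures on the mass shells are $\rd\mu_1$ and $\rd\mu_0$.
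\item $(\cdot|\cdot)$ is the covariant inner product and $\|\cdot\|$ the positive Fock norm. The $\|\cdot\|_N$ are Schwartz seminorms.
\item $X\lesssim Y$ means $X\le CY$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. The coefficient of $e^n$ in a formal series $X$ is $X^{[n]}$.
\end{itemize}

\section{Models and main theorem}\label{sec:models}

\subsection{Time-ordered products}

In both models the vertex is $\cL=J\cdot A$ with $A$ massless. In the scalar model $A$ is a scalar and $J=\psi^2/2$. In QED $A$ is the vector potential in the Feynman gauge and $J^\mu=\overline\psi\gamma^\mu\psi$.

We impose the axioms of~\cite[Sec.~2.2]{Du}: the initial condition, Poincar\'e covariance, symmetry, causality, Wick expansion, the bound on the scaling degree, unitarity, covariance under C, P and T, the field equations and, in QED, the Ward identities. Vacuum expectation values (VEVs) with an odd number of massive fields are zero. We use the following known facts~\cite{EG,DF,Du}. Products with fewer than $n$ arguments that satisfy the axioms can be extended to $n$ arguments. A VEV of order $n$ which is not fixed by the field equations can be changed by derivatives of the delta function of order at most $\omega$ that respect the symmetries, unitarity and the Ward identities. With $l$ photon legs, $\omega=4-l$ if there is no electron leg and $\omega=1-l$ if there are two.

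Here the \emph{legs} are the fields that stay normally ordered in the Wick expansion of
\[
T(f)=\int f(x_1,\ldots,x_n)\,\mathrm{T}(\cL(x_1),\ldots,\cL(x_n))\,\rd x .
\]
The kernel of a Wick monomial is $t(F)$, where $t$ is a VEV of a time-ordered product of sub-polynomials of $\cL$ and $F$ is $f$ times the plane waves of the legs. Every such $t$ satisfies
\begin{equation}\label{eq:temp}
|t(F)|\le C\|F\|_N,\qquad t\Big(\sum\nolimits_j\partial_{x_j}F\Big)=0 .
\end{equation}
In QED, if $t$ has only photon legs and one of them is at $x_i$, the Ward identity reads $\partial^{x_i}_\mu t^\mu=0$.

Suppose that no point of a subset $I$ of the vertices lies in the causal past of the other points. Then the time-ordered product factorizes. By the Wick theorem $t$ is then a sum of products of two VEVs and of two-point functions, called \emph{lines}, that run from the earlier group to the later one. The connected part of $t$ is given by the analogous sum over connected graphs, whose nodes are connected VEVs within the two groups.

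\subsection{Modified S-matrix and modified fields}

We recall the definitions of~\cite[Sec.~5]{Du}. A profile is a real $\eta\in\mathcal S(\R^4)$ of integral one. The currents $J_{\rout/\rin}(\eta;x)$ are sums over the electrons present in a state. An electron of momentum $v$ contributes
\[
\sj(v)\int_{\pm\tau>0}\eta(x-\tau v)\,\rd\tau,\qquad \sj(v)=\tfrac12(v|J(0)|v).
\]
Thus $\sj=1/2$ in the scalar model, and $\sj$ is $v$ times the charge in QED. The Dollard modifiers are
\begin{multline*}
S^\ras_{\rout/\rin}(\eta,g)=\exp\Big(-\ri e\int g\,J_{\rout/\rin}\cdot A\Big)\\
\times\exp\Big(\frac{\ri e^2}{2}\iint g(x)g(y)\frac{\delta((x-y)^2)}{4\pi}\,g_{\mu\nu}\,{:}J^\mu_{\rout/\rin}(x)J^\nu_{\rout/\rin}(y){:}\Big),
\end{multline*}
with $g_{\mu\nu}$ replaced by $-1$ in the scalar model.

The sector operator is $\cR(\eta,g)=\exp(-\ri e\int g\,\underline J\cdot A)$. Here $\underline J$ is a superposition of numerical incoming currents, weighted by a compactly supported signed measure of finite variation. In QED the measure is $\varrho_0+Q_{\mathrm{el}}\varrho_1$, where $Q_{\mathrm{el}}$ is the charge operator and $\varrho_0,\varrho_1$ have total weights $0,1$.

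Let $S(g)=\sum_n(\ri e)^nT(g^{\otimes n})/n!$ and let $C_{\ret/\adv}(g;h)$ be the Bogoliubov fields of a polynomial $C$, smeared with $h\in\mathcal S(\R^4)$. Put $W_\rin=S^\ras_\rin\cR^{-1}$ and $W_\rout=\cR S^\ras_\rout$. Then
\[
S_\rmod=W_\rout SW_\rin,\quad C_{\ret,\rmod}=W_\rin^{-1}C_\ret W_\rin,\quad C_{\adv,\rmod}=W_\rout C_\adv W_\rout^{-1}.
\]
The domain $\cD_2$ consists of vectors with finitely many particles. Their wave functions are Schwartz functions of the electron momenta and of the photon energies and directions, supported away from coinciding electron momenta. As usual, $g_\epsilon(x)=g(\epsilon x)$ with real $g\in\mathcal S(\R^4)$ and $g(0)=1$. The intertwining operators of~\cite[Thm.~5.10]{Du}, whose coefficients preserve $\cD_2$, are
\begin{equation}\label{eq:V}
\begin{aligned}
V_\rout(\eta',\eta)&=\lim_{\epsilon\searrow0}W_\rout(\eta',g_\epsilon)W_\rout(\eta,g_\epsilon)^{-1},\\
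V_\rin(\eta',\eta)&=\lim_{\epsilon\searrow0}W_\rin(\eta',g_\epsilon)^{-1}W_\rin(\eta,g_\epsilon).
\end{aligned}
\end{equation}

\subsection{Statement of the result}

\begin{thm}\label{thm:main}
In both models there are time-ordered products, satisfying the axioms, with the following properties for every profile and sector measure.

\noindent(A) Let $X$ be $S_\rmod$ or $C_{\ret/\adv,\rmod}(h)$, where $C$ is any polynomial in the fields and their derivatives, electrically neutral in QED. For every $n$ and $\Psi,\Psi'\in\cD_2$ there is $\gamma>0$ such that
\[
(\Psi|X^{[n]}(\eta,g_\epsilon)\Psi')=(\Psi|X^{[n]}(\eta)\Psi')+O(\epsilon^\gamma),
\]
where the form $X^{[n]}(\eta)$ does not depend on $g$.

\noindent(B) For any two profiles,
\begin{align*}
S_\rmod(\eta')&=V_\rout(\eta',\eta)S_\rmod(\eta)V_\rin(\eta,\eta'),\\
C_{\ret/\adv,\rmod}(\eta')&=V_{\rin/\rout}(\eta',\eta)C_{\ret/\adv,\rmod}(\eta)V_{\rin/\rout}(\eta,\eta').
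\end{align*}

\noindent(C) In QED the form $S_\rmod(\eta)$ and the modified fields of $F_{\mu\nu}$ and $J^\mu$ commute with the free BRST charge.
\end{thm}

We add three comments.
\begin{enumerate}
\item The theorem contains Conjecture~5.12 of~\cite{Du}. In QED the states may include photons of unphysical polarization.
\item The translation covariance derived from the conjecture in~\cite[Sec.~8]{Du} now holds unconditionally.
\item As in the conjecture, the convergence is that of matrix elements. The low-order results of~\cite{Du} hold in norm, and we make no such claim in higher orders.
\end{enumerate}

\section{Test functions and states}\label{sec:classes}

We fix the order and a bound on the particle numbers. All objects are families indexed by a large parameter $R$, and $\Lambda=R^a$ with $a>0$ small. The letters $N$ and $c$ denote positive exponents. They may depend on the order, on the particle numbers and on the exponents in the hypotheses, but \emph{never on $a$}. Multiplicative constants may depend on $a$.

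We write $X\prec Y$ if $|X|\lesssim\Lambda^NY$, and $X\gg Y$ if $X\ge\Lambda^NY$ with $N$ sufficiently large. A quantity is \emph{tame} if it is $\prec1$, \emph{moderate} if it is $O(R^N)$, and \emph{negligible} if it is $O(R^{-j})$ for every $j$. For vectors the last two notions refer to norms weighted by powers of the energy. An operation \emph{costs} $K$ if applying it $j$ times multiplies the bound by at most $C_jK^j$.

An integration by parts that gains $\Lambda^{-1}$ at each step turns a moderate expression into a negligible one. By~\eqref{eq:temp} all our operators are moderate between the weighted spaces, so we discard negligible errors without comment. In Secs.~\ref{sec:complex}--\ref{sec:photons} we use only $\Lambda\ge R^a$. There $\Lambda$ may be replaced by any larger moderate parameter.

\begin{dfn}
(A) An \emph{$L$-bump}, $L\ge1$, is a tame function of $x_1,\ldots,x_n$ such that derivatives cost $\prec1/L$ and, on its support, all $x_j$ lie in a fixed ball of radius $\prec L$.

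\noindent(B) A \emph{symbol} is a tame function supported in $|x_j|\lesssim R$ on which $\partial_{x_j}$ costs $\min(1,\Lambda^N/|x_j|)$.

\noindent(C) A wave function is \emph{regular} if its norm is tame and the operations $p^0$, $\nabla_{\vec p}$ for each electron and $k^0$, $\log k^0$, $k^0\nabla_{\vec k}$ for each massless particle have tame cost, in any combination. It is \emph{separated} if in addition the total energy is $O(\Lambda)$ and $|\vec p_i-\vec p_j|\gtrsim\Lambda^{-1}$ for $i\ne j$.
\end{dfn}

We shall use the following observations.
\begin{itemize}
\item For any grouping of the variables, a bump, symbol or regular function is a \emph{tame sum} of products of functions of the same type. This means that the factors are uniformly of that type and that the coefficients have tame $\ell^1$ norm. To see this, localize dyadically and expand in Fourier series.
\item By interpolation, a regular vector of norm $\prec\delta^2$ is $\delta$ times a regular vector.
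\item In a separated state the velocities obey $1-|\vec v_i|\gtrsim\Lambda^{-2}$ and $|\vec v_i-\vec v_j|\gtrsim\Lambda^{-4}$.
\item If derivatives of $f$ cost $K$, then by~\eqref{eq:temp} each Wick monomial of $T(f)$ transfers a four-momentum of size at most $\Lambda K$.
\end{itemize}
The next two lemmas are proved in Appendix~\ref{app:part}.

\begin{lem}\label{lem:clusters}
Let $\kappa\le\Lambda^{-7}$, and let $\kappa^{-1}$ and $r_0\gg1$ be tame. Every symbol is a tame sum of products $\bigotimes_Bf_B$ of symbols. Here $B$ runs over at most $n+1$ balls, called \emph{clusters}, with centres $z_B$ and radii $L_B\le\kappa|z_B-z_{B'}|$ for $B'\ne B$. The variables of $f_B$ lie in $B$. The \emph{central} cluster, which may contain no variable, has $z_B=0$ and $r_0\le L_B\prec1$. The other clusters satisfy $|z_B|\prec L_B$, with exponents independent of $r_0$. The operator $T(\bigotimes f_B)$ is the product of the $T(f_B)$ ordered by the times $z_B^0$.
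\end{lem}

\begin{lem}\label{lem:gap}
The set of configurations of diameter at least $d$ has a finite partition of unity, with derivatives of cost $1/d$, with the following property. For each of its elements there are a proper subset $I$ and a four-velocity $u$ from a fixed finite set such that $u\cdot(x_i-x_j)\gtrsim d$ for $i\in I$, $j\notin I$ on the support. The element is symmetric within $I$ and within its complement.
\end{lem}

\section{Complex electron mass}\label{sec:complex}

For real $\theta$ put $t^\theta(x)=\re^{\Delta\theta}t(\re^\theta x)$, where $\Delta$ is the total canonical dimension of the arguments of $t$. These distributions factorize with electron lines of mass $\re^\theta$, and
\begin{equation}\label{eq:scaling}
\partial_\theta t^\theta(F)=-t^\theta(DF),\qquad D=\sum\nolimits_jx_j\cdot\partial_{x_j}+4n-\Delta .
\end{equation}
Let $U=\{|\theta|\le1/4,\ \mathrm{Im}\,\theta\le0\}$. When an electron line runs forward in time we represent it by
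\[
\int\frac{\rd^3\vec p}{(2\pi)^32\omega}\,\re^{-\ri\omega x^0+\ri\vec p\cdot\vec x},\qquad\omega=(\vec p^{\,2}+\re^{2\theta})^{1/2},
\]
with an extra polynomial factor in QED. For $\theta\in U$ we have $\mathrm{Re}\,\omega\approx\langle\vec p\rangle$ and $-\mathrm{Im}\,\omega\approx|\mathrm{Im}\,\theta|/\langle\vec p\rangle$.

\begin{lem}\label{lem:analytic}
The distributions $t^\theta$ extend continuously to $U$ and holomorphically to its interior, and they satisfy~\eqref{eq:temp} uniformly. Covariance, the Ward identities for photon legs, Eq.~\eqref{eq:scaling} and the factorization across a time gap remain valid.
\end{lem}

\begin{proof}
We use induction on $n$ and work in relative coordinates $\xi$. Let $F$ be supported where the diameter is $\approx d$, with $0<d<\infty$. Apply Lemma~\ref{lem:gap} and factorize. The exponentials of the lines are bounded. Invariance of the earlier factor under time translations gains arbitrary inverse powers of the sum of the frequencies of the lines. Hence the integrals converge, are holomorphic in $\theta$, and are bounded by $C(d+1/d)^N\|F\|_N$.

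Summing over dyadic $d$, we obtain the extension for all $F$ that vanish to a sufficiently high order at $\xi=0$. It remains to treat finitely many functions $F_\alpha=\xi^\alpha\chi(\xi)$, with $\chi=1$ near zero. The function $DF_\alpha$ is a multiple of $F_\alpha$ plus a function that vanishes near zero. Therefore~\eqref{eq:scaling} is a linear differential equation for $t^\theta(F_\alpha)$ with a holomorphic source, and it provides the extension. The listed identities hold for real $\theta$, hence in $U$.
\end{proof}

Suppose that $t$ has only photon legs, and declare each of them incoming or outgoing. We write $t[f]$ for the operator between tensor powers of the one-photon space whose kernel is $t(f\prod\re^{\pm\ri k_i\cdot x_i})$.

\begin{lem}\label{lem:nopairs}
Let $f$ be moderate and supported in a moderate ball, with a time gap $d$ between two groups of vertices. In the factorization of $t^\theta[f]$ the terms with electron lines are negligible in each of the following cases.

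\noindent(a) $\theta=-\ri y$, the incoming energy and the cost of derivatives are at most $K$, and $yd\ge\Lambda^2(1+K)$.

\noindent(b) $\theta=0$ and, in some moderately boosted frame, the incoming energy is $o(1)$ and derivatives cost at most $\Lambda^{-1}$.
\end{lem}

\begin{proof}
In case (a), if a line has $|\vec p|\ge\Lambda(1+K)$, we integrate by parts in the time translation of the earlier group. Otherwise an electron line supplies a factor $\exp(-\mathrm{const}\,\Lambda)$. In case (b) the earlier group absorbs energy $o(1)$ and emits energy at least $1$, so the same integration by parts applies.
\end{proof}

\section{Soft limit and renormalization}\label{sec:soft}

Put $X=(x_1+\ldots+x_n)/n$ and regard translation invariant distributions as distributions in $\xi=(x_j-X)_j$. A family $s_q$, $q\in\R^3$, has \emph{degree} $\nu$ if
\begin{equation}\label{eq:degree}
|\partial_q^\beta s_q(f(\cdot/L))|\le CL^{\nu+|\beta|}\langle Lq\rangle^N\|f\|_N,\qquad L\ge1,\quad|\beta|\le2 .
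\end{equation}
A single distribution of degree $\nu$ is $\prec L^{4+\nu}$ on $L$-bumps.

Consider the terms of the time-ordered product with one incoming and one outgoing electron leg and with photon legs at $x_1,\ldots,x_l$. Amputate the photon legs. The kernel between $p=(1,\vec0)$ and the momentum $p'$ with $\vec p\,'=q$ has the form $\re^{\ri(p'-p)\cdot X}s_q(\xi)$. In QED it is a matrix in the spin basis defined by pure boosts. We compare $s_q$ with the eikonal distribution
\[
s^\eik(F)=2\,\sj^{\otimes l}\int\rd^3\vec y\,\rd^n\tau\;F\big((\tau_1,\vec y),\ldots,(\tau_n,\vec y)\big)\,W(\tau_{l+1},\ldots,\tau_n).
\]
Here $\sj=\sj(p)$, and $W$ is the symmetrized Wightman function of the field $\sj\cdot A(\tau,\vec0)$. The distribution $s^\eik$ is homogeneous of degree $l-1$. The commutator of $A$ vanishes at distinct points of a timelike line, so the eikonal distributions satisfy causal factorization. They also satisfy the unitarity relations, since they are the coefficients of a Weyl operator.

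Set $\sigma=1/2$ in the scalar model and $\sigma=l+1/2$ in QED.

\begin{thm}\label{thm:soft}
The time-ordered products can be chosen so that the axioms and the following statements hold in every order.

\noindent(A) Let $t$ be connected, with $l$ photon legs and no electron legs. Then $t^\theta=\tilde t+t_\loc$, where $\tilde t$ has degree $l-\sigma-4$ uniformly in $\theta\in U$. The term $t_\loc$ vanishes except in QED for $l=2,4$. In these cases it is a covariant, conserved combination of fourth derivatives of the delta function, with bounded coefficients.

\noindent(B) The family $s_q-s^\eik$ has degree $l-3/2$.
\end{thm}

\begin{proof}
For $n=1$ we have $t=0$, and (B) follows from $(p'|J(0)|p)=2\sj+O(|q|)$. Assume both statements below order $n$, and choose any admissible products of order $n$. We first prove the bounds for $f$ supported in $1/2\le|\xi|\le2$. Then Lemma~\ref{lem:scales} gives them for all $f$, up to uniquely determined local terms, which we have to remove.

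\emph{Part (A).} Multiply $f(\xi/L)$ by $L^{-4}\chi(X/L)$ with $\int\chi=1$, apply Lemma~\ref{lem:gap} and factorize. Integrate by parts in the time translation of the earlier group. Each step gains the inverse of $L$ times the total frequency of the lines. Thus the terms with electron lines are smaller than any power of $1/L$, and the photon momenta are $O(1/L)$ up to rapidly decreasing tails.

After rescaling, each photon line gives $L^{-2}$. A connected factor with $l'$ legs gives $O(L^{l'-1/2})$ in the scalar model and $O(1)$ in QED. There are at least two factors and one line. So the total is $O(L^{l-1-4})$ in the scalar model and $O(L^{-2-4})$ in QED, which is better than required.

The local terms have order at most $4-l$ in the scalar model and at most $4$ in QED. By uniqueness they are covariant, symmetric and conserved. They also satisfy the reality condition imposed by unitarity. Indeed, that condition expresses $T+(-1)^nT^*$ through products of lower order, and at $\theta=0$ the above estimate applies to such products for every $f$. Hence we may subtract all local terms of order at most $4-l$ at $\theta=0$. They then vanish for real $\theta$ by scaling, and in $U$ by analyticity.

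In QED $l$ is even by the Furry theorem, so odd orders are excluded by Lorentz covariance. Moreover, the Fourier transform of a conserved local term vanishes when any photon momentum is zero, as one sees by differentiating the Ward identity. Since $l-1$ photon momenta are independent, its order is at least $l-1$. Only the stated terms $t_\loc$ remain.

\emph{Part (B).} The number $s_q(f(\cdot/L))$ is the kernel of the product smeared with $f(\xi/L)L^{-4}\chi(X/L)\re^{-\ri(p'-p)\cdot X}$. Split and factorize as before. Up to rapidly decreasing tails, the earlier factor transfers four-momentum $O(\langle Lq\rangle/L)$. So it cannot emit more electrons than it absorbs. Since its number of electron legs is even, only two kinds of terms survive:
\begin{itemize}
\item one factor is of the type $s$ and the other has no electron legs;
\item both factors are of the type $s$, and they are joined by an electron line of momentum $p_1$.
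\end{itemize}
In both cases the photon momenta and $\vec p_1$ are $O(\langle Lq\rangle/L)$. By (A), a factor with $l'$ photon legs and no electron legs is $O(L^{l'-1/2})$. Hence terms of the first kind have degree $l-3/2$.

In terms of the second kind, boost the later factor to the rest frame of $p_1$ and replace both factors by $s^\eik$. The relative error is $O(L^{-1/2})$. Next drop the boost and the kinetic energies in the phases, at a relative cost $O(1/L)$. The integral over $\vec p_1$ now identifies the two positions $\vec y$. What remains is the factorized form of $s^\eik$. All errors are polynomial in $Lq$. A derivative in $q$ acts on a phase or on the factor that carries the outgoing leg, and costs $L$. This proves the bound on the annulus.

The possible local terms have order at most one in $(\partial_\xi,q)$ if $l=0$, and order zero if $l=1$. As in (A), they inherit the symmetries and the reality condition.

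Let $l=0$. Terms linear in $\partial_\xi$ vanish by permutation symmetry, and terms linear in $q$ by rotation and parity invariance. The constant term is a multiple of the unit spin matrix, the same for both charges. We remove it by mass renormalization.

Let $l=1$. In the scalar model the term is absent for $n=2$, where $s=s^\eik=0$. For $n\ge3$ we remove it by renormalizing the vertex. In QED it is a multiple of $p^\mu\delta(\xi)$, by rotation and parity invariance. Both $s_0$ and $s^\eik$ are conserved in $x_1$, whereas $p^\mu\delta(\xi)$ is not for $n\ge2$. So this term vanishes.
\end{proof}

From now on we use these time-ordered products.

\section{Scattering of photons}\label{sec:photons}

In this section $t$ has only photon legs, and it is connected except in Thm.~\ref{thm:exterior}. We consider two regimes:
\[
\text{(a)}\ \ \theta=-\ri y\ \text{ with }y^{-1}\text{ tame},\qquad\qquad\text{(b)}\ \ \theta=0 .
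\]
We omit the index $\theta$ and denote the total incoming momentum by $P$.

\subsection{Operator bound}

For $Q\in V^+$ let $\|\cdot\|_Q$ be the operator norm in which vector indices are summed with the Euclidean metric of the rest frame of $Q$.

\begin{lem}\label{lem:op}
Let $f$ be an $L$-bump in the frame of a four-velocity $u$. Let $M\gg1$ be tame, $Q\gtrsim Mu/L$ and $\mu=\sqrt{Q^2}$, and let $L$, $u$ and $Q/\mu$ be moderate. Assume that $\mu$ is tame in regime (a) and $\mu=o(1)$ in regime (b). Then on the subspace $P\lesssim Q$
\[
\|\tilde t[f]\|_Q\prec\mu^\sigma,\qquad\|t_\loc[f]\|_Q\prec\mu^l .
\]
\end{lem}

\begin{proof}
We use induction on $n$.

\emph{Step 1: choice of the frame.} Cover $V^+$ with bounded overlap by unit balls of a Riemannian metric invariant under Lorentz transformations and dilations. This covers our subspace by sets on which $P+Mu/L\approx Q'$, with $Q'\lesssim Q$. In the frame $u$ the momentum transfer is $\prec1/L$. Since $M\gg1$, the outgoing momentum lies in a slightly enlarged set. By orthogonality it suffices to treat one set.

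Let $\mu'=\sqrt{Q'^2}$. The boost between $Q'$ and $Q$ is $O(\mu/\mu')$. Passing from $\|\cdot\|_{Q'}$ to $\|\cdot\|_Q$ therefore costs $(\mu/\mu')^l$ in QED and nothing in the scalar model. This loss is compensated by the factors $\mu'^\sigma$ and $\mu'^l$. Hence we may assume that $Q=(\mu,\vec0)$ and that $P+Mu/L\approx Q$ for both the incoming and the outgoing momentum.

\emph{Step 2: a chain of cells.} Put $x^\pm=x^0\pm x^3$. For $\ell_+\ge\ell_-$ consider the cell
\[
\cO(\ell_+,\ell_-)=\{|x^+|\le\ell_+,\ |x^-|\le\ell_-,\ |x_\perp|\le(\ell_+\ell_-)^{1/2}\}.
\]
It is comparable to a ball of radius $(\ell_+\ell_-)^{1/2}$ in its own frame. After a rotation, $f$ is a bump for the cell with $\ell_\pm=Lu^\pm$. The light-cone components of $Mu/L$ are $M/\ell_\mp$, so $\ell_-\gtrsim M/\mu$.

Let $\ell_0=\min(\ell_-,C_0M/\mu)$ with a large constant $C_0$. Start from $\cO(\ell_0,\ell_0)$ and double both lengths until they reach $\ell_-$. Then double the first length until it reaches $\ell_+$. This gives $O(\log R)$ cells $\cO_j$. Choose smooth cutoffs $\chi_j$ that restrict all differences $x_i-x_1$ to $\cO_j$, and set the last cutoff equal to $1$. Write $f=f\chi_0+\sum_jf(\chi_j-\chi_{j-1})$. Decompose the $j$-th term further by a partition of unity in $x_1$ into translates of $\cO_j$.

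For $j=0$ each piece is an $\ell_0$-bump, and $1/\mu\lesssim\ell_0\prec1/\mu$. By Thm.~\ref{thm:soft} the kernel of $\tilde t$ is $\prec\mu^{\sigma-l}$ and that of $t_\loc$ is $\prec1$. Each leg contributes $O(\mu)$ to the Hilbert--Schmidt norm, so the piece obeys the claimed bounds.

For $j\ge1$ the term $t_\loc$ does not contribute. Let $u'$ and $L'$ be the frame and the radius of $\cO_j$. In that frame the diameter is $\gtrsim L'$, so we apply Lemma~\ref{lem:gap} and factorize. We have $Q\gtrsim Mu'/L'$, which gives $L'\gtrsim M/\mu$ and $u'\cdot Q\lesssim\mu^2L'/M$. Thus Lemma~\ref{lem:nopairs} removes the electron lines. What remains is a tame sum of compositions of operators of lower order, with intermediate momenta $\lesssim Q$. By induction each term is $\prec\mu$ in the scalar model and $\prec\mu^{l+2}$ in QED. In both cases it is $\prec\mu^\sigma$.

\emph{Step 3: the sum over translates.} If $\ell_+\le C_0M/\mu$, the number of translates is tame and we are done. Otherwise $P^-\gtrsim\mu$. If also $\ell_->C_0M/\mu$, then $P^2\gtrsim\mu^2$. The same holds for the outgoing momentum. Cover the incoming and outgoing configurations by finitely many products of smooth cutoffs in the variables $k_i/\mu$, with small supports. Let $X_\nu$ be the operator of the $\nu$-th translate, placed between two such products.

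Suppose first that $\cO_j$ has thickness $\ell_-$. Then all translates lie in a slab $|x^-|\prec\ell_-$. One of the cutoffs imposes $k^-\gtrsim\mu$. By non-stationary phase, the two-point function containing this cutoff is negligible unless $|x|\lesssim|x^-|+\Lambda/\mu$.

Suppose next that the thickness is smaller. Then $\cO_j$ is a ball and $P^2\gtrsim\mu^2$. Two of the cutoffs restrict their photons to energies $\approx\mu$ and to disjoint caps of directions. For $|x|\gg1/\mu$ the two corresponding two-point functions are concentrated in disjoint cones, so their product is negligible.

In both cases $X_\nu X_{\nu'}^\dagger$ and $X_\nu^\dagger X_{\nu'}$ are negligible for all but a tame number of $\nu'$, given $\nu$. The Cotlar--Stein lemma~\cite{St} gives $\|\sum_\nu X_\nu\|\prec\sup_\nu\|X_\nu\|$.
\end{proof}

Now let $u=(1,\vec0)$. Let $P^0$ be tame in regime (a) and $o(1)$ in regime (b), and let $L\gg1$. The lemma gives $\|t[f]\|\prec1$. Applying it on each of the sets of Step~1, where $\mu'^2\prec P^2+1/L$, we also get
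\begin{equation}\label{eq:lowmass}
\|\tilde t[f]\|\prec(\delta+1/L)^{1/4}\quad\text{on the subspace }P^2\le\delta .
\end{equation}

\subsection{Decay on regular states}

In QED the term $t_\loc$ is not small in norm on photons of unphysical polarization. We therefore use the norms
\[
\|\phi\|_+=\|\phi\|+\sum\nolimits_i\|k_i^0\nabla_{\vec k_i}(k_i\cdot\phi)\|,\qquad\|\phi\|_-=\sup\{|(\phi'|\phi)|:\|\phi'\|_+\le1\},
\]
where $k_i\cdot\phi$ is the contraction with the vector index of the $i$-th photon. In the scalar model both norms are set equal to $\|\cdot\|$. For regular vectors $\|\phi\|_+$ is tame.

We call $f$ \emph{locally symmetric} if, for every set of variables, its Taylor series along their diagonal is symmetric in those variables. This property is preserved by $D$, by symmetric cutoffs and by the cutoffs of Lemma~\ref{lem:gap}. In a product expansion it can be retained for any one chosen factor, by taking Fourier coefficients in the other variables.

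\begin{lem}\label{lem:loc}
Let $f$ be a locally symmetric $L$-bump, let the energies be tame, and let $1/L\le\delta^4\le1$. Let $\chi$ be a bounded function of the incoming momenta, supported where all $k_i\cdot k_j\le\delta^4$. Then $\|t_\loc[f]\chi\phi\|_-\prec\delta^{1/2}\|\phi\|_+$.
\end{lem}

\begin{proof}
The kernel is a covariant quartic polynomial in the photon momenta and in the Fourier variables $q_j$ of $f$, integrated against the Fourier transform of $f$. Each $q_j$ is $\prec1/L$. Apart from the polynomial, the kernel is bounded by a tame multiple of $L^4$ times a rapidly decreasing function of $L(P-P')/\Lambda^N$, where $P'$ is the outgoing momentum. Restrict $P^0+1/L$ to a dyadic interval $\approx E$. The integral of this majorant over one, two or three on-shell photons is $\prec L/E$, $1$ or $E/L$, respectively. The last bound uses that the other side then has a single photon.

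Let $l=2$. If both legs are on the same side, the Hilbert--Schmidt norm is $\prec L^{-2}$. Otherwise write the polynomial in terms of $k$ and the $q_j$. The terms without $q_j$ contain $k^2=0$. By symmetry, the terms linear in the $q_j$ involve only $q=k'-k$. They contain $k^2=0$ or $k\cdot q=-q^2/2$. So the polynomial is $\prec E^2/L^2$, and the Schur test gives a norm $\prec1/L$.

Let $l=4$. By the Schur test the majorant defines an operator of tame norm. Terms with a factor $q_j$ are therefore $\prec1/L$. The remaining polynomial vanishes when one of the momenta is zero. So it is $\prec\delta$ if some photon energy is below $\delta$.

Otherwise all four directions agree up to angles $\prec\delta$. On momenta parallel to a null vector, covariance forces the polynomial to be a multiple of $k_1\otimes k_2\otimes k_3\otimes k_4$. Hence, up to an error $\prec\delta$, every leg is contracted with its own momentum. Two of the legs, say the first and the second, belong to the same wave function $\phi''$. By the Sobolev inclusion $H^1(S^2)\subset L^4(S^2)$, the restriction of $k_1\cdot\phi''$ to angles $\prec\delta$ between $\vec k_1$ and $\vec k_2$ has norm $\prec\delta^{1/2}\|\phi''\|_+$.
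\end{proof}

\begin{lem}\label{lem:decay}
Let $f$ be a symbol. In regime (a) let the incoming energy be tame. In regime (b) let it be $o(1)$, and let $f$ be supported where all $|x_j|\gg1$.

\noindent(A) The operator $t[f]$, also in the presence of spectators, has tame norm with respect to each of $\|\cdot\|$, $\|\cdot\|_+$ and $\|\cdot\|_-$.

\noindent(B) If $f$ is locally symmetric and supported where all $|x_j|\ge r$, and $\phi$ is regular, then $\|t[f]\phi\|_-\prec r^{-c}$.

The same holds with the incoming and outgoing legs exchanged.
\end{lem}

\begin{proof}
We use induction on $n$. Decompose $f$ into $O(\log R)$ pieces on which $\max|x_j|\approx r'$. Pieces with tame $r'$ are bounded by~\eqref{eq:temp}, so let $r'\gg1$. Split a piece into a part of diameter $\gtrsim r'$ and an $r'$-bump on which all $|x_j|\approx r'$. By Lemmas~\ref{lem:gap} and~\ref{lem:nopairs} the first part factorizes into operators of lower order.

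(A) The bound for $\|\cdot\|$ follows by induction for the first part and from Lemma~\ref{lem:op} for the bump. By the Ward identity, contraction of a leg with $k_i$ replaces $f$ by $\partial_{x_i}f$. A further operation $k_i^0\nabla_{\vec k_i}$ produces a tame multiple of $x_i$, and $x_i\partial_{x_i}f$ is again a symbol. So $t[f]$ and its adjoint are bounded with respect to $\|\cdot\|_+$. The bound for $\|\cdot\|_-$ follows by duality.

(B) For the first part, expand $\phi$ in products. Apply the induction hypothesis to one of the earlier factors and (A) to all others.

For the bump, write $r$ for $r'$ and let $b>0$ be small. Use smooth cutoffs to write $\phi=\phi_1+\phi_2$, where all $k_i\cdot k_j\le r^{-b}$ on $\phi_1$ and some $k_i\cdot k_j\gtrsim r^{-b}$ on $\phi_2$. By~\eqref{eq:lowmass} and Lemma~\ref{lem:loc} the contribution of $\phi_1$ is $\prec r^{-b/8}$.

For $\phi_2$ replace $\Lambda$ by $\Lambda'=\Lambda r^b$. Then $\phi_2$ is regular, with exponents independent of $b$. It is a tame sum of functions in which two photons have energies at least $\Lambda'^{-N}$ and lie in caps separated by at least $\Lambda'^{-N}$. The wave of each of these photons is negligible outside a tame neighbourhood of the double cone over its cap. For small $b$ and $r\gg1$, the two vertices that absorb them are therefore at distance at least $r\Lambda'^{-N}$. So we may restrict $f$ to diameters $\gtrsim r\Lambda'^{-N}$ and factorize.

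The induction hypothesis and (A), both used with $\Lambda'$, give the bound $\Lambda'^Nr^{-c'}$, with $N$ and $c'$ independent of $b$. It remains to take $b\le c'/(2N)$.

The argument with the legs exchanged is the same, with the later factors in place of the earlier ones.
\end{proof}

We can now return to the physical mass, with no restriction on the energies.

\begin{thm}\label{thm:exterior}
Let $\theta=0$, let $t$ be any VEV with only photon legs, $f$ a symbol, and $\phi,\phi'$ regular. Then $(\phi|t[f]\phi')\prec1$. If $f$ is locally symmetric and supported where $\max|x_j|\ge r$, then $(\phi|t[f]\phi')\prec r^{-c}$.
\end{thm}

\begin{proof}
By product expansion we may assume that $t$ is connected. The quantity equals $t(F)$, where $F$ is $f$ times the waves of $\phi$ and $\phi'$. The operator $D$ acts on $f$ and, as the dilation $k\cdot\partial_k$, on the wave functions. It preserves all hypotheses and has some tame cost $K$. By~\eqref{eq:scaling}, for every $m$,
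\[
t(F)=\sum_{j<m}\frac{(-\ri y)^j}{j!}\,t^{-\ri y}(D^jF)-\ri\int_0^y\frac{(-\ri s)^{m-1}}{(m-1)!}\,t^{-\ri s}(D^mF)\,\rd s .
\]
Take $y=1/(\Lambda K)$. By Lemma~\ref{lem:analytic} the remainder is $O(R^N\Lambda^{-m})$, with $N$ independent of $m$. Choosing $m$ large, we reduce the theorem to regime (a).

The first bound is now Lemma~\ref{lem:decay}(A). For the second, decompose dyadically so that $\max|x_j|\approx r'\gtrsim r$, and apply Lemma~\ref{lem:gap} to the points $0,x_1,\ldots,x_n$. The group that does not contain the origin is non-empty, and all its points satisfy $|x_j|\gtrsim r'$. It is either earlier or later than the remaining vertices, if there are any. Factorize, and apply Lemma~\ref{lem:decay}(B) to one connected factor of this group and Lemma~\ref{lem:decay}(A) to the rest.
\end{proof}

\section{Interior of the light cone}\label{sec:cone}

We treat the past. The statements for the future follow by unitarity and time reversal. Put $\kappa_0=\Lambda^{-3}$.

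\subsection{Dollard modifiers}

Write $E_\eta(g)=S^\ras_\rin(\eta,g)^{-1}$. For $g$ vanishing near the origin, let $E(g)$ be the same operator with $\eta$ replaced by the delta function. It describes point charges moving along straight lines through the origin. We define $T^\eik$ by $E(g)=\sum_n(\ri e)^nT^\eik(g^{\otimes n})/n!$ and polarization. By the Weyl relations these products satisfy causal factorization. So does $E_\eta$, up to the self-phases removed by normal ordering. If the gap is $\gg1$, the missing term is negligible, because it couples timelike separated parts of one smeared world line through $\delta(x^2)$.

\begin{lem}\label{lem:dollard}
The following statements hold in each order.

\noindent(A) If $g$ is a symbol, the modifiers, the sector operator and their inverses preserve the class of separated vectors.

\noindent(B) If moreover $g$ is supported in $|x|\ge r\gg1$, then $E(g)-E_\eta(g)$ maps separated vectors to $r^{-1}$ times separated vectors.

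\noindent(C) Let $R=\epsilon^{-2}$. On $\cD_2$ the errors in the limits~\eqref{eq:V} are $\epsilon^{1/2}$ times separated vectors.
\end{lem}

\begin{proof}
The Weyl factors are smeared with the functions
\[
\int_{-\infty}^0\re^{\ri\tau k\cdot v}G(\tau,k)\,\rd\tau,\qquad G(\tau,k)=\int\eta(y)\,\re^{\ri k\cdot y}g(y+\tau v)\,\rd^4y .
\]
The amplitude $G$ decreases rapidly in $k$, and $\tau\partial_\tau$ has tame cost on it. So the integral is $\prec\min(R,1/k^0)$ and decreases rapidly in $k$. Integration by parts in $\tau$ shows that $k^0\nabla_{\vec k}$ and $\nabla_{\vec v}$ have tame cost. Hence the integral is regular.

The Coulomb phase of two electrons is an integral over $x_i=y_i+\tau_iv_i$, $i=1,2$. The region where $\tau_1$ is tame gives a tame contribution. For $|\tau_1|\gg1$, perform the $\tau_2$ integral with the delta function. The resulting integrand is $\prec1/|\tau_1|$, and its derivatives in $y_i$ are $\prec1/\tau_1^2$. Derivatives in $v_i$ have tame cost, because the velocities are separated. This proves (A).

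In (B) only $k^0\prec1/r$ and $|\tau|\gtrsim r$ contribute, and $G(\tau,k)-g(\tau v)\prec k^0+1/|\tau|$. The phases differ by an integral of order $\int_r^\infty\rd\tau/\tau^2$. The same bounds hold for the derivatives.

In (C) the function $\eta$ is replaced by $\eta-\eta'$, which has integral zero. The smearing function then differs from its limit by $\prec\min(1,\epsilon/k^0)$. This controls both the Weyl factor and the phases produced by the Weyl relations. The integrand of the Coulomb phase is $\prec1/\tau_1^2$, and $g_\epsilon-1=O(\epsilon|x|)$. So the error of this phase is $\prec\epsilon$.
\end{proof}

\subsection{Eikonal approximation}

Let $B$ be a non-central cluster at distance $r=|z_B|$. Keep those terms of $T(f_B)$ that have either no electron legs, or one incoming and one outgoing electron leg. Insert a smooth cutoff $k^0\le\Lambda^N/r$ on every photon leg. Call the result $T^\soft(f_B)$.

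\begin{lem}\label{lem:softpart}
On energies $O(\Lambda)$, the operator $T^\soft(f_B)$ is a tame sum of products of photon creators and annihilators with regular wave functions and of at most one one-electron operator. The latter has tame norm and preserves regularity.
\end{lem}

\begin{proof}
For $x\in B$, expand the cut-off plane wave $\re^{\pm\ri k\cdot x}$ in a tame sum of terms $r^{-1}\phi(k)F(x)$, with $\phi$ regular and $F$ an $r$-bump. The coefficients without electron legs are $\prec r^{-1/2}$ by Thm.~\ref{thm:soft}(A). By Thm.~\ref{thm:soft}(B) and a tame boost, the one-electron kernels are $\prec r^3$ and decrease rapidly in $r|p-p'|/\Lambda^N$. So the Schur test applies. By covariance, the commutator with a Lorentz generator of the electron is the same operator with the corresponding vector field applied to the bump. This has tame cost.
\end{proof}

\begin{lem}\label{lem:eikonal}
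Let $f$ be a symbol supported where all $x_j^0\le-r$ and $|\vec x_j|\le(1-\kappa_0/8)|x_j^0|$, with $r\gg1$. If $\Phi$ is separated, then $T(f)\Phi-T^\eik(f)\Phi$ is $r^{-1/4}$ times a separated vector.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:clusters} and factorization it suffices to treat one cluster $B$. Let $r=|z_B|$. On $B$ we have $k^0r\prec|k\cdot x|$. Integration by parts in $k\cdot\partial_k$ shows that absorbed photons have $k^0\prec1/r$. Integration by parts in $\vec p$ shows that an absorbed electron has $|\vec v-\vec z_B/z_B^0|\le\Lambda^{-5}$. So at most one electron is absorbed. The energy balance, taken in the rest frame of that electron if there is one, excludes pair creation and gives $k^0\prec1/r$ for the emitted photons. Thus $T(f_B)\Phi=T^\soft(f_B)\Phi$, and this vector is separated.

By Thm.~\ref{thm:soft} we may drop the terms without electron legs and replace $s_q$ by $s^\eik$. The error is $\prec r^{-1/2}$ in norm. Since $p-p'\prec1/r$, we may also replace the incoming momentum $p$ by $p'$, both in the wave function and in the direction of the world line. The error is $\prec1/r$. In the rest frame of $p'$, the integral over $p$ then sets $\vec y=0$, again up to $\prec1/r$. The result is $T^\eik(f_B)\Phi$. Both vectors are regular, so interpolation completes the proof.
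\end{proof}

\subsection{Absence of hard quanta}

In the next lemma the earlier vertices may lie anywhere, also outside the light cone.

\begin{lem}\label{lem:absorb}
There is an exponent $N_0$, depending only on the order and the particle numbers, with the following property. Let $\Phi$ be separated. Let $B$ be a cluster of radius $L$ and centre $z$, with $z^0<0$, and let $f'$ be the product of the functions of all earlier clusters. Let $\zeta\gg1$ and $o=(\zeta,\vec0)$. Assume that $o-z=\rho u$ for a four-velocity $u$, where $\rho\ge\Lambda^{N_0}\zeta$ and $L\le\rho^2/(100|z|)$.

Then in $T(f_B)T(f')\Phi$ every photon absorbed by $T(f_B)$ has $u\cdot k\le\Lambda^{N_0}\zeta/\rho$. At most one electron is absorbed, and its velocity satisfies $|\vec v-\vec z/z^0|\lesssim\Lambda^{-5}$.
\end{lem}

\begin{proof}
Move the origin to $o$ and put $\rho(x)=\sqrt{x^2}$ on $V^-$. Call a vector \emph{$K$-controlled} if it has the following properties. Its norm and its energy are moderate. Its electrons have energies $O(\Lambda)$ and momenta separated by $\gtrsim\Lambda^{-1}$. Finally, $\nabla_{\vec p}$ for each electron and $k\cdot\partial_k$ for each photon cost $K$. Since $\zeta\gg1$, the vector $\Phi$ is $\Lambda\zeta$-controlled. In this proof $N_1$ denotes exponents that depend only on the order and the particle numbers.

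\emph{Step 1.} Equip $V^-$ with the Riemannian metric $(\rd\log\rho(x))^2+\rd H^2$, where $\rd H^2$ is the hyperbolic metric of the direction. Let $F$ be moderate and supported in a ball of radius $\Lambda^{-6}$ around $-\rho_*u_*$. Assume that its derivatives cost $\zeta/\rho_*$ in the frame $u_*$. Let $\Xi$ be $K$-controlled, with $\zeta\le K\le\Lambda^{-N_1}\rho_*$. We claim that $T(F)\Xi$ is $\Lambda^{N_1}K$-controlled, for a suitable $N_1$.

On the support of $F$ we have $|k\cdot x|\approx\rho_*\,u_*\cdot k$. So absorbed photons satisfy $u_*\cdot k\le\Lambda K/\rho_*$. An absorbed electron has velocity within $\Lambda^{-5}$ of that of $u_*$. Hence there is at most one, and if there is one, then $u_*^0=O(\Lambda)$. The energy balance in the frame $u_*$, or in the rest frame of the electron, excludes pairs. It also bounds the emitted energies and the recoil by $O(\Lambda K/\rho_*)$ in that frame. Insert the corresponding smooth cutoffs.

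The dilation of an emitted photon produces $k\cdot x=O(\Lambda K)$. A Lorentz generator of the emitted electron is transferred by covariance to the absorbed electron, to $F$ and to the photon waves, at a cost $\Lambda^{N_1}K$. The claim follows from~\eqref{eq:temp}.

\emph{Step 2.} Among the $n+1$ shells $2^{-j-2}\rho<\rho(x)<2^{-j-1}\rho$, $0\le j\le n$, one contains no vertex of $f'$. The sets $\{x\in V^-:\rho(x)\ge\mathrm{const}\}$ contain their own causal past. A partition of unity therefore writes $T(f')$ as a sum, with moderate coefficients, of products $T(f'')T(f''')$. Here $\rho(x)\gtrsim\rho$ at the vertices of $f'''$, and the vertices of $f''$ lie outside the set where $\rho(x)\ge\rho/2$.

Decompose $f'''$ into clusters with respect to the above metric, ordered by decreasing $\rho(x)$ (see Appendix~\ref{app:part}). A vector of unit length in this metric has Euclidean length $O(|x|)$. Hence, as $f'$ is a symbol and $\zeta\gg1$, Step~1 applies to each cluster. We conclude that $T(f''')\Phi$ is $\Lambda^{N_1}\zeta$-controlled. This determines $N_0$.

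\emph{Step 3.} On $B$ we have $|k\cdot x|\approx\rho\,u\cdot k$. Thus the particles of $T(f''')\Phi$ that are absorbed in $B$ obey the assertion, by the integrations by parts of Step~1.

Let $3B$ be the concentric ball of radius $3L$. On $3B$ we have $\rho(x)>\rho/2$, so the vertices of $f''$ are not in its past. They are not in its future either, because they belong to earlier clusters. Hence a line from $f''$ to $B$ has $|\vec x|-|x^0|\gtrsim L$. The total energy entering $B$ is $O(\Lambda)$, so we may insert an energy cutoff on such lines. By non-stationary phase an electron line is then negligible. So is a photon line with a smooth cutoff $u\cdot k\gtrsim\Lambda^{N_0}\zeta/\rho$. Indeed, this cutoff varies on a scale $\gtrsim\zeta/|z|$, and $L\zeta/|z|\ge\Lambda$.
\end{proof}

\section{Uniform bounds}\label{sec:bounds}

Put $\kappa_1=\Lambda^{-2N_0-8}$, and let
\[
\mathcal E_r=\{|x|\ge r,\ |\vec x|\ge(1-\kappa_0/2)|x^0|\}.
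\]
We say that $f$ \emph{has a vertex in} $\mathcal E_r$ if one of its variables lies in $\mathcal E_r$ throughout its support.

\begin{thm}\label{thm:bounds}
Let $f$ be a symbol and let $\Phi,\Phi'$ be separated.

\noindent(A) We have $(\Phi|T(f)\Phi')\prec1$. If $f$ has a vertex in $\mathcal E_r$, then $(\Phi|T(f)\Phi')\prec r^{-c}$.

\noindent(B) Suppose that all variables of $f$ lie in the union of a ball of tame radius around the origin and the cone $\{|\vec x|\le-(1+\kappa_1)x^0\}$. Then $\|T(f)\Phi\|_+\prec1$. If $f$ has a vertex in $\mathcal E_r$, then $\|T(f)\Phi\|_-\prec r^{-c}$. One additional vertex, with an arbitrary polynomial $C$, may be placed in the ball.
\end{thm}

\begin{proof}
Apply Lemma~\ref{lem:clusters} with $\kappa=\kappa_1/10$. We choose $r_0$ large compared with the exponents of the states and of the non-central clusters. Each $f_B$ may be taken symmetric. Call a non-central cluster \emph{interior} if $|\vec z|\le(1-\kappa_0)|z^0|$ and \emph{exterior} otherwise. Call it \emph{deep} if $|\vec z|\le(1-2\kappa_0)|z^0|$. All intermediate energies are $O(\Lambda)$, so all electron speeds are at most $1-10\kappa_0$.

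Apply Lemma~\ref{lem:absorb}, with a tame $\zeta$, to the interior clusters in the past. We start with the latest one, so that the earlier operators are still unchanged at each step. By the energy balance, each $T(f_B)$ may be replaced by $T^\soft(f_B)$, and by its part without electron legs if $B$ is not deep. In (A) we do the same in the future. By~\eqref{eq:temp} the kernels of the central cluster are regular, once the energies are cut off.

(A) Expand the product by the Wick theorem. We claim that electron lines between an exterior cluster and any other kind of factor are negligible. A line with our energy cutoff is negligible if $|\vec x|-(1-10\kappa_0)|x^0|\ge\Lambda$. This excludes lines between exterior clusters and the central one. It also excludes lines from an exterior cluster to a later deep cluster in the past.

The electron that enters a deep cluster in the past therefore comes from $\Phi'$, through a chain of such clusters. By Lemma~\ref{lem:softpart} it leaves the cluster with a regular wave function. A regular electron wave with speed at most $1-10\kappa_0$ is negligible on exterior clusters, since $r_0\gg1$. This also covers the electrons that come directly from $\Phi'$. The future is treated in the same way, and the claim follows.

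Now sum over all lines that join exterior clusters to one another, including the electron lines. By causal factorization this reconstructs a single VEV $t$ with only photon legs. It is smeared with the product $f_{\mathrm{ext}}$ of the exterior functions $f_B$, which is a locally symmetric symbol. All other factors are tame sums of regular products. Hence the matrix element is a tame sum of terms $(\phi|t[f_{\mathrm{ext}}]\phi')$ with regular $\phi,\phi'$. If $r\gg1$, a vertex in $\mathcal E_r$ belongs to an exterior cluster. Both bounds now follow from Thm.~\ref{thm:exterior}.

(B) Choose $r_0$ so large that the given ball lies in the central cluster. Then all other clusters are in the past. To an exterior cluster we apply Lemma~\ref{lem:absorb} with $\zeta=10^3\kappa_1|z|$, again proceeding from later clusters to earlier ones. Here $\rho^2\gtrsim\zeta|z|$, and the hypotheses hold. The cluster absorbs no electrons, and it absorbs only photons with $u\cdot k=O(\Lambda^{-1})$. So it creates no pairs.

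In the frame $u$, whose boost is tame, we are therefore in regime (b) of Lemma~\ref{lem:decay}. Thus the exterior factors are tamely bounded with respect to $\|\cdot\|_\pm$. So are the interior and central factors, because their photon wave functions are regular. This proves the first bound.

If there is a vertex in $\mathcal E_r$, the earliest exterior cluster is at distance $\gtrsim r$. It acts on a regular vector, so Lemma~\ref{lem:decay}(B) gives the second bound. The vertex $C$ occurs only in the central cluster, where we used nothing but~\eqref{eq:temp}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Put $R=\epsilon^{-2}$. Up to negligible errors we may cut off $g_\epsilon$ at $|x|=R$ and $h$ at $|x|=\Lambda$, and replace $\Psi,\Psi'$ by separated vectors. Then $g_\epsilon$ is a symbol, uniformly for $g$ in bounded subsets of $\mathcal S(\R^4)$. By Lemma~\ref{lem:dollard} the coefficients of
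\[
\Phi=W_\rout(\eta,g_\epsilon)^*\Psi,\qquad\Phi'=W_\rin(\eta,g_\epsilon)\Psi'
\]
are separated. All statements below refer to a fixed order. Let $r$ satisfy $1\ll r\le R^{1/4}$.

\subsection{Scattering matrix}

\emph{Removal of the exterior.} Choose a symbol $\vartheta$, independent of $g$, which equals $1$ on the part of $\{|x|\le R\}$ outside $\mathcal E_r$ and is supported in
\[
\{|x|\le2r\}\cup\{|\vec x|\le(1-\kappa_0/4)|x^0|\}.
\]
By Thm.~\ref{thm:bounds}(A), replacing $S(g_\epsilon)$ by $S(\vartheta g_\epsilon)$ changes $(\Phi|S(g_\epsilon)\Phi')$ by $\prec r^{-c}$.

\emph{Cancellation with the modifiers.} Use smooth cutoffs in $x^0/r$ to write $\vartheta g_\epsilon=g_-+g_0+g_+$. Here $g_\pm$ is supported in $\pm x^0\ge8r$ and $g_0$ in $|x^0|\le9r$. Let $g_{0\pm}$ be $g_0$ times a cutoff that equals $1$ for $\pm x^0\ge4r$ and $0$ for $\pm x^0\le3r$. By causality,
\begin{gather*}
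S(\vartheta g_\epsilon)=Y_+S(g_0)Y_-,\\
Y_-=S(g_{0-})^{-1}S(g_{0-}+g_-),\qquad Y_+=S(g_{0+}+g_+)S(g_{0+})^{-1}.
\end{gather*}
Lemmas~\ref{lem:eikonal} and~\ref{lem:dollard}(B) allow us to replace $S$ by $E_\eta$ in $Y_-\Phi'$. The error is $r^{-1/4}$ times a separated vector. The factorization of $E_\eta$ gives
\[
E_\eta(g_{0-})^{-1}E_\eta(g_{0-}+g_-)=E_\eta(g_0)^{-1}E_\eta(g_0+g_-).
\]
On separated vectors the current $J_\rin$ is negligible wherever $g_0+g_-\ne g_\epsilon$. So $E_\eta(g_0+g_-)$ cancels the modifier $S^\ras_\rin(\eta,g_\epsilon)$ in $\Phi'$, and
\begin{equation}\label{eq:Y}
Y_-\Phi'=S^\ras_\rin(\eta,g_0)\,\cR(\eta,g_\epsilon)^{-1}\Psi'+r^{-1/4}\,(\text{separated vector}).
\end{equation}
There is an analogous formula for $Y_+^*\Phi$. Using Thm.~\ref{thm:bounds}(A) for the error terms, we obtain
\begin{equation}\label{eq:reduced}
(\Psi|S_\rmod(\eta,g_\epsilon)\Psi')=(\Psi|\cR(\eta,g_\epsilon)\,Z(g_0)\,\cR(\eta,g_\epsilon)^{-1}\Psi')+O(\Lambda^Nr^{-c}),
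\end{equation}
where $Z(g_0)=S^\ras_\rout(\eta,g_0)S(g_0)S^\ras_\rin(\eta,g_0)$.

\emph{Comparison of two switching functions.} The operator $Z(g_0)$ conserves the charge and is multilinear in $g_0$, with tempered kernels~\cite[Thm.~5.8]{Du}. It depends on the field $A$ only in the region $|x|\lesssim r$. Conjugation with $\cR$ shifts $A$ by a multiple of $D_0*(g_\epsilon\underline J)$, where $D_0$ is the commutator function. Since $D_0$ is supported on the light cone, the shift in that region depends on $g_\epsilon$ only at $|x|\lesssim r$, up to the rapidly decreasing tails of $\eta$.

For two switching functions $g,g'$ we have $g_\epsilon-g'_\epsilon=O(\epsilon\langle x\rangle)$, and all derivatives of this difference are $O(\epsilon)$. So the main terms of~\eqref{eq:reduced} for $g$ and $g'$ differ by $O(\epsilon r^N)$. Consequently
\[
|(\Psi|S^{[n]}_\rmod(\eta,g_\epsilon)\Psi')-(\Psi|S^{[n]}_\rmod(\eta,g'_\epsilon)\Psi')|\lesssim\Lambda^Nr^{-c}+\epsilon r^N .
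\]
The exponents do not depend on $a$, and we may assume $N\ge1$. Take $r=\epsilon^{-1/(2N)}$, and then take $a$ so small that $r\gg1$ and $\Lambda^N\le r^{c/2}$. The right-hand side is $O(\epsilon^\gamma)$ with $\gamma>0$.

Apply this to $g'(x)=g(\lambda x)$, uniformly in $\lambda\in[1/2,1]$, and sum over dyadic values of $\epsilon$. We obtain convergence at the rate $\epsilon^\gamma$. For general $g'$ the same inequality shows that the limit does not depend on $g$. This proves (A) for the scattering matrix.

\subsection{Interacting fields}

Consider the retarded field; the advanced one is obtained by time reversal. Now $\Phi=W_\rin\Psi$ and $\Phi'=W_\rin\Psi'$. By unitarity,
\[
(\Phi|C_\ret(g;h)\Phi')=\big(S(g)\Phi\,\big|\,\mathrm T\big(C(h)\,\re^{\ri e\cL(g)}\big)\Phi'\big).
\]
This expression depends on $g$ only in the causal past of the support of $h$. So we may multiply $g$ by a symbol that equals $1$ there and has the support required in Thm.~\ref{thm:bounds}(B). We pair $\|\cdot\|_+$ with $\|\cdot\|_-$. It follows that the matrix element is tame, and that replacing $g_\epsilon$ by $\vartheta g_\epsilon$ changes it by $\prec r^{-c}$.

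By causality $C_\ret(\vartheta g_\epsilon;h)=Y_-^{-1}C_\ret(g_0;h)Y_-$. Hence~\eqref{eq:Y} yields~\eqref{eq:reduced} for the field, with
\[
Z(g_0)=S^\ras_\rin(\eta,g_0)^{-1}C_\ret(g_0;h)S^\ras_\rin(\eta,g_0).
\]
The comparison of switching functions is unchanged. This completes the proof of (A).

\subsection{Change of profile and BRST invariance}

For $\epsilon>0$ the identities in (B) hold by definition, with the operators under the limits in~\eqref{eq:V}. By Lemma~\ref{lem:dollard}(A),(C) and Thm.~\ref{thm:bounds}, replacing these operators by their limits changes the matrix elements by $\prec\epsilon^{1/2}$. The limits preserve $\cD_2$, so (A) implies (B) if $a$ is small.

For (C) we use the algebraic observation made in~\cite{Du} in the last comment on Conj.~5.12. The commutator of the BRST charge with $A_\mu$ is a multiple of $\partial_\mu\mathsf c$, where $\mathsf c$ is the ghost field. The charge commutes with $F_{\mu\nu}$ and with all currents. Integrate by parts. The Ward identities remove the divergence of $J$. The divergences of $J_{\rout/\rin}$ and $\underline J$ are $\pm\eta Q_{\mathrm{el}}$, and their contributions cancel between the left and the right factors.

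In each remaining term exactly one vertex $g_\epsilon J\cdot A$ is replaced by $(\partial_\mu g_\epsilon)J^\mu\mathsf c$. This vertex lies either in a time-ordered product or in one of the Weyl factors. The function $\epsilon^{-1}\partial_\mu g_\epsilon$ is a symbol. In our estimates the ghost is simply a massless leg that stays external. The tame bounds of Lemma~\ref{lem:dollard}(A) and Thm.~\ref{thm:bounds} were proved for each placement of the legs separately, and did not use local symmetry. So they apply to these terms. The matrix elements of the commutator are therefore $\prec\epsilon$. Since the BRST charge preserves $\cD_2$, part (C) follows. \qed

\section{Summary and outlook}

We proved that the modified scattering matrix and the modified interacting fields of~\cite{Du} have an adiabatic limit in every order, in QED and in the scalar model. The renormalization conditions are those of Thm.~\ref{thm:soft}. They fix the mass and the charge of the electron and remove the relevant and marginal photon couplings at zero momentum.

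The result concerns the coefficients of formal power series, regarded as forms on $\cD_2$. We did not construct an invariant domain on which these forms can be multiplied. The exponent $\gamma$ given by the proof decreases with the order and is presumably far from optimal. It would be interesting to decide whether the error is $O(\epsilon^{1-\delta})$ for every $\delta>0$. The charged fields of QED, which are not covered by the conjecture, also remain to be constructed.

\appendix

\section{Partitions of unity}\label{app:part}

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
In each variable use a partition of unity subordinate to the ball of radius $r_0$ around the origin and to balls of radius $(\kappa/4)^{n+2}|z|$ around points $z$ outside it. The number of balls is tame. Expand each piece in products. This gives the central ball and at most $n$ other balls.

If two balls violate the required inequality, replace them by one ball that contains both. Give it the centre of one of them, namely the origin if the central ball is involved. Its radius is at most $2/\kappa$ times the larger of the two radii. The procedure stops after at most $n$ steps. The radii of non-central balls stay below $\kappa|z|$. So the central ball absorbs only balls at tame distance, and its radius remains tame.

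Finally, the radii are much smaller than the distances between the centres. If a point of $3B$ lies in the causal past of a point of $3B'$, the time difference of the centres is therefore comparable to their distance, and $z_B^0<z_{B'}^0$. This gives the factorization.
\end{proof}

The same merging procedure works for the metric used in Lemma~\ref{lem:absorb}, with moderately many initial balls of equal radius. The Minkowski metric on $V^-$ is conformal to $(\rd\log\rho)^2-\rd H^2$. Along a future-directed causal curve, $\log\rho$ thus decreases by at least $1/\sqrt2$ times the Riemannian length. So $-\log\rho$ plays the role of time.

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Fix four four-velocities that span $\R^4$. For one of them the numbers $u\cdot x_j$ have a spread $\gtrsim d$, and hence a gap $\gtrsim d$. Take the functions $\prod_{i\in I,j\notin I}\chi(u\cdot(x_i-x_j)/d)$, with a suitable smooth step function $\chi$, and divide them by their sum over $I$ and $u$.
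\end{proof}

\section{Summation over scales}

The following lemma is a large-distance version of the usual extension of distributions of given scaling degree~\cite{BF}.

\begin{lem}\label{lem:scales}
Let $\nu\notin\mathbb Z$, and assume that $\nu>-2$ or that $s_q$ does not depend on $q$. Suppose that~\eqref{eq:degree} holds for $L=1$, and for all $L$ if $f$ is supported in $1/2\le|\xi|\le2$. Then there are unique constants $c_{\alpha\beta}$ such that
\[
s_q-\sum_{|\alpha|+|\beta|<-\nu}c_{\alpha\beta}\,q^\beta\partial^\alpha\delta
\]
has degree $\nu$. The bounds are uniform in additional parameters, and holomorphic dependence on such parameters is preserved.
\end{lem}

\begin{proof}
Write $s=\sum_\ell s^\ell$, where $\ell=1,2,4,\ldots$ and $s^\ell$ is the part at $|\xi|\approx\ell$. The first part includes the origin. Let $m=\max(0,\lceil-\nu\rceil)$. Expand $s^\ell_q(f)$ jointly in $q$ and in the Taylor series of $f$ at zero, up to order $m-1$. The coefficients $c^\ell_{\alpha\beta}$ are $O(\ell^{\nu+|\alpha|+|\beta|})$. Hence they are summable, and we let $c_{\alpha\beta}$ be their sum.

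Now test with $f(\cdot/L)$. For $\ell\le L$ the Taylor remainder is $O(\ell^\nu(\ell/L)^m\langle Lq\rangle^N)$. Since $\nu+m>0$, these remainders sum to the required bound. For $\ell>L$ the terms $s^\ell_q$ are controlled by the rapid decrease of $f$, and the tails of the series $\sum_\ell c^\ell_{\alpha\beta}$ also contribute $O(L^\nu\langle Lq\rangle^N)$. Derivatives in $q$ are estimated in the same way. Uniqueness holds because a non-zero local term of order less than $-\nu$ does not have degree $\nu$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} J.~Aguilar, J.~M.~Combes, A class of analytic perturbations for one-body Schr\"odinger Hamiltonians, Commun. Math. Phys. 22 (1971) 269.
\bibitem{ABCH} M.~Ammon, K.~Brandts, F.~Capone, J.~Hollweck, A generating functional for infrared-safe QED amplitudes, arXiv:2608.18205.
\bibitem{BS} P.~Blanchard, R.~Seneor, Green's functions for theories with massless particles (in perturbation theory), Ann. Inst. H. Poincar\'e A 23 (1975) 147.
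\bibitem{BF} R.~Brunetti, K.~Fredenhagen, Microlocal analysis and interacting quantum field theories, Commun. Math. Phys. 208 (2000) 623.
\bibitem{Bu} D.~Buchholz, Collision theory for massless bosons, Commun. Math. Phys. 52 (1977) 147.
\bibitem{Do} J.~D.~Dollard, Asymptotic convergence and the Coulomb interaction, J. Math. Phys. 5 (1964) 729.
\bibitem{Du} P.~Duch, Infrared problem in perturbative quantum field theory, arXiv:1906.00940.
\bibitem{Du2} P.~Duch, Weak adiabatic limit in quantum field theories with massless particles, Ann. Henri Poincar\'e 19 (2018) 875, arXiv:1801.10147.
\bibitem{DF} M.~D\"utsch, K.~Fredenhagen, A local (perturbative) construction of observables in gauge theories: the example of QED, Commun. Math. Phys. 203 (1999) 71.
\bibitem{EG} H.~Epstein, V.~Glaser, The role of locality in perturbation theory, Ann. Inst. H. Poincar\'e A 19 (1973) 211.
\bibitem{EG2} H.~Epstein, V.~Glaser, Adiabatic limit in perturbation theory, in: Renormalization Theory, Reidel, 1976.
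\bibitem{FS} I.~Frolov, A.~Schwarz, Infrared problem in quantum electrodynamics, arXiv:2608.00204.
\bibitem{KS} T.~Kawai, H.~P.~Stapp, Quantum electrodynamics at large distances I--III, arXiv:quant-ph/9503002, quant-ph/9511031, quant-ph/9502007.
\bibitem{Kl} S.~Klainerman, Uniform decay estimates and the Lorentz invariance of the classical wave equation, Commun. Pure Appl. Math. 38 (1985) 321.
\bibitem{KF} P.~P.~Kulish, L.~D.~Faddeev, Asymptotic conditions and infrared divergences in quantum electrodynamics, Theor. Math. Phys. 4 (1970) 745.
\bibitem{La} P.~V.~Landshoff, Model for elastic scattering at wide angle, Phys. Rev. D 10 (1974) 1024.
\bibitem{MS} G.~Morchio, F.~Strocchi, The infrared problem in QED: a lesson from a model with Coulomb interaction and realistic photon emission, arXiv:1410.7289.
\bibitem{PU} K.~Prabhu, S.~Upadhyay, Infrared finite scattering theory: non-relativistic Coulomb scattering, arXiv:2611.29691.
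\bibitem{St} E.~M.~Stein, Harmonic Analysis, Princeton University Press, 1993.
\bibitem{We} S.~Weinberg, Infrared photons and gravitons, Phys. Rev. 140 (1965) B516.
\bibitem{YFS} D.~R.~Yennie, S.~C.~Frautschi, H.~Suura, The infrared divergence phenomena and high-energy processes, Ann. Phys. 13 (1961) 379.
\end{thebibliography}

\end{document}
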